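\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\UU}{\mathbb U}
\newcommand{\XX}{\mathbb X}
\newcommand{\bM}{\mathbf M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ma}{\mathrm{Ma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\numberwithin{equation}{section}

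\begin{document}

\title{Derivation and fluctuations of Boltzmann shocks\\ in a gas of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using resolvent estimates for the adjoint linearized Boltzmann equation, together with the recent long-time Boltzmann--Grad limit theorems, we derive a planar shock wave from Newtonian hard-sphere dynamics and determine the law of its thermal fluctuations. On the hydrodynamic time scale the shock layer fluctuates by a rigid displacement. The displacement is an explicit Gaussian field, built from the Lopatinski determinant of the Euler shock. In particular, the mean position of the front is a Brownian motion with an explicit diffusion coefficient, and its corrugations approach a stationary law with spectrum proportional to $1/|k|$. The results hold for all shocks of small amplitude, and for shocks of any amplitude that have a spectrally stable profile.
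\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with the behavior, in an actual gas of hard spheres, of a standing shock profile
\begin{equation}\label{prof}
f(t,x,y,\xi)=F(x,\xi),\qquad F(\pm\infty,\cdot)=M_\pm,
\end{equation}
of the Boltzmann equation
\begin{equation}\label{boltz}
\D_tf+\xi\cdot\nabla f=Q(f,f):=\int B\,(f'f'_*-ff_*)\,d\xi_*\,d\Omega .
\end{equation}
Here $(x,y)\in\RR\times\RR^2$ is position, $\xi=(\xi_1,\xi_\perp)$ is velocity, $\Omega\in S^2$, and $B=((\xi-\xi_*)\cdot\Omega)_+$. Primes refer to the velocities $\xi'=\xi-((\xi-\xi_*)\cdot\Omega)\Omega$ and $\xi'_*=\xi+\xi_*-\xi'$. We denote by $\UU$ the span of the collision invariants $1,\xi_1,\xi_2,\xi_3,|\xi|^2$.

The Maxwellians $M_\pm$ have density $\rho_\pm$, velocity $(u_\pm,0,0)$, pressure $p_\pm$ and sound speed $c_\pm=(5p_\pm/3\rho_\pm)^{1/2}$. The gas enters from the left, with Mach number $\Ma=u_-/c_->1$. With the abbreviations $u=u_+$, $c=c_+$, $d=u_--u_+$, the Rankine--Hugoniot conditions give
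\begin{equation}\label{RH}
\begin{gathered}
\rho_+u=\rho_-u_-,\qquad p_+-p_-=\rho_-u_-d,\\
c^2=u(u+\tfrac43d),\qquad c_-^2=u_-(u-\tfrac13d),
\end{gathered}
\end{equation}
so that $0<d<3u$ and $0<u<c$.

We call the profile \emph{regular} if it is continuous and nonnegative, and if for some Maxwellian $\bM$ and some $\alpha,\vartheta>0$
\begin{equation}\label{reg}
M_\pm+e^{\vartheta|x|}\,|\D_x^j(F-M_\pm)|\le C\,\bM^{1+\alpha},\qquad \pm x\ge0,\quad j\le2 .
\end{equation}
Regular profiles exist for $\Ma$ close to $1$ by \cite{CN,LY,MZ}; see Section \ref{smallprof}.

The particle system is the following. Spheres of diameter $\mu^{-1/2}$ move freely in $\RR^3$ and collide elastically. Their initial law is a Poisson process on $\RR^6$ of intensity $\mu f_0$, conditioned on the absence of overlaps. There is no other randomness. If $z_i(t)\in\RR^6$ are their states, we set
\[
\pi_t(a)=\frac1\mu\sum_ia(z_i(t)),\qquad \zeta_t(a)=\sqrt\mu\,\big(\pi_t(a)-\EE\,\pi_t(a)\big).
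\]
To have finitely many particles, we place the shock in a large cloud. Fix $\chi\in C_c^\infty(\RR^3;[0,1])$ equal to $1$ near the origin, and put
\begin{equation}\label{cloud}
\chi_R=\chi(\cdot/R),\qquad F^R=\chi_R\,F(\chi_R\,x,\xi).
\end{equation}
We take for $f_0=f_0^R$ any nonnegative function in $C_c^\infty(\RR^6)$ such that $|f_0^R-F^R|\le R^{-1}\bM^{1+\alpha/2}$. The hydrodynamic scale is described by a large parameter $T$, the inverse Knudsen number. \emph{Limits are always taken in the order $\mu\to\infty$, then $R\to\infty$, then $T\to\infty$.}

We next describe the limit. For $\re\lambda>0$ and $k\in\RR^2$, let
\[
r=\sqrt{\lambda^2+(c^2-u^2)|k|^2},\quad \re r>0,\qquad v=\xi-(u,0,0),
\]
and define
\begin{equation}\label{ell}
\begin{aligned}
\ell(\lambda,k)&=\tfrac13(c\lambda+ur)|v|^2-c(u\lambda+cr)v_1+ic(c^2-u^2)\,k\cdot\xi_\perp\in\UU,\\
\Delta(\lambda,k)&=(p_+-p_-)\big(c\,r^2+2u\lambda r+c\,\Ma^{-2}\lambda^2\big).
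\end{aligned}
\end{equation}
The function $\Delta$ is the Lopatinski determinant of the Euler shock \cite{E,M}. Let $b(\cdot,k)$ be the $\UU$-valued function on $\RR_+$ whose Laplace transform is $\ell/\Delta$. Set
\begin{equation}\label{Gamma}
\begin{aligned}
\cQ(a,\tilde a)&=\int\xi_1\,a\,\overline{\tilde a}\,(M_--M_+)\,d\xi,\qquad a,\tilde a\in\UU,\\
\Gamma(t,s,k)&=\int_0^{\min(t,s)}\cQ\big(b(t-\tau,k),b(s-\tau,k)\big)\,d\tau .
\end{aligned}
\end{equation}
A \emph{transverse test function} is a real function $\vp(y)$ whose unitary Fourier transform lies in $C_c^\infty(\RR^2)$. We denote by $h$ the centered Gaussian field with
\begin{equation}\label{hcov}
\EE\,h(t,\vp)\,h(s,\tilde\vp)=\int\Gamma(t,s,k)\,\hat\vp(k)\,\overline{\hat{\tilde\vp}(k)}\,dk .
\end{equation}
The proof will exhibit \eqref{hcov} as a limit of covariances, so that $h$ exists.

Finally, write $[\psi]=\psi'+\psi'_*-\psi-\psi_*$, and introduce the adjoint linearized operators
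\begin{equation}\label{adj}
L_f^*\psi=\int B\,f_*\,[\psi]\,d\xi_*\,d\Omega,\qquad
\cL_\eta=\xi_1\D_x+i\eta\cdot\xi_\perp+L_F^*,\quad\eta\in\RR^2,
\end{equation}
acting on functions of $x$ with values in $\XX=L^2(\bM\,d\xi)$. For strong shocks we shall need spectral stability, in one space dimension only.

\begin{ass}\label{spec}
If $\re\lambda\ge0$, $\cL_0\psi=\lambda\psi$, and $(1+|x|)^{-n}\psi\in L^2(\RR;\XX)$ for some $n$, then $\psi$ is a collision invariant independent of $x$.
\end{ass}

We can now state the main result.

\begin{theo}\label{main}
Let $F$ be a regular profile.

\textup{(i)} For $a\in C_c^\infty(\RR^6)$ and $t\ge0$, $\pi_t(a)$ converges in probability to $\int aF$. On the hydrodynamic scale, with $a^T=a(x/T,y/T,\xi)$,
\[
T^{-3}\pi_{Tt}(a^T)\longrightarrow\int_{x<0}a\,M_-+\int_{x>0}a\,M_+\qquad\text{in probability.}
\]

\textup{(ii)} There is $\eps_0>0$ with the following property. Suppose that $F$ is the small-amplitude profile with $\Ma\le1+\eps_0$, or that $F$ has any amplitude and satisfies Assumption \ref{spec}. For real $S\in C_c^\infty(\RR\times\RR^3)$ and a transverse test function $\vp$, put $a^{T,R}=S(x,\xi)\,\vp(y/T)\,\chi_R$. Then
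\begin{equation}\label{clt}
T^{-3/2}\,\zeta_{Tt}(a^{T,R})\longrightarrow-\,h(t,\vp)\iint S\,\D_xF\,dx\,d\xi
\end{equation}
in law, jointly for any finite number of triples $(t,S,\vp)$.
\end{theo}

Thus every observable localized in the shock layer sees, to leading order, only a translation of the profile. The translation at time $Tt$ and transverse position $Ty$ is $(\mu T)^{-1/2}h(t,y)$, and its law depends only on the end states.

\begin{cor}\label{brown}
\textup{(i)} Let $\|\vp\|_{L^2}=1$ and $\vp_L=L^{-1}\vp(\cdot/L)$. As $L\to\infty$, the finite-dimensional laws of $h(\cdot,\vp_L)$ converge to those of a Brownian motion of variance $Dt$, where
\begin{equation}\label{Dform}
D=\frac{\int\xi_1\,e_-^2\,(M_--M_+)\,d\xi}{\big(\int e_-\,(M_--M_+)\,d\xi\big)^2}>0,
\qquad e_-=\tfrac13|v|^2-c\,v_1 .
\end{equation}
For a fixed upstream density and pressure,
\[
D\sim\frac{4\,c_-}{15\,\rho_-(\Ma-1)}\quad(\Ma\to1),\qquad
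D\sim\frac{\sqrt5-1}{6}\,\frac{u_-}{\rho_-}\quad(\Ma\to\infty).
\]

\textup{(ii)} As $t\to\infty$, $h(t,\cdot)$ converges in law to the Gaussian field with spectrum $\sigma^2/|k|$, that is, with covariance $\sigma^2/(2\pi|y-\tilde y|)$. Here, for any unit vector $k_0$,
\[
\sigma^2=\frac1{2\pi}\int_\RR\frac{\cQ(\ell,\ell)}{|\Delta|^2}(i\omega,k_0)\,d\omega\in(0,\infty).
\]
\end{cor}

Small-amplitude Boltzmann profiles were constructed by Caflisch and Nicolaenko \cite{CN}. Liu and Yu \cite{LY} proved that they are nonnegative and stable under zero-mass perturbations, and Yu \cite{Y2} removed the mass condition. M\'etivier and Zumbrun \cite{MZ} gave a new construction with nearly Maxwellian decay in velocity, which we use throughout. Limits from the Boltzmann equation to Euler flows with weak shocks were obtained in \cite{Y1,HWWY,CKK}. All these works start from the kinetic equation, and their perturbations decay at infinity. Thermal noise does not: it reaches the shock at a constant rate for all time.

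On the microscopic side, Deng, Hani and Ma \cite{DHM} extended Lanford's theorem to the lifespan of a regular Boltzmann solution, and deduced in \cite{DHM2} the Euler limit for smooth flows. The theory of fluctuations out of equilibrium is due, for short times, to Spohn \cite{S} and to Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. It was extended to the same lifespan in the preprint \cite{OA}. We use \cite{DHM} and \cite{OA} as stated in Theorem \ref{BG}. Part (i) of Theorem \ref{main} is a short deduction from \cite{DHM}. The substance of the paper is the long-time analysis behind part (ii). This is a theorem on the fluctuating Boltzmann equation (Proposition \ref{basic}), and is independent of both references.

Brownian motion of a shock is known for stochastic particle systems with one conservation law, notably the asymmetric exclusion process, treated by Ferrari and Fontes \cite{FF}. Formula \eqref{Dform} is the gas-dynamical counterpart of their diffusion coefficient. For a gas, the random walk of a shock has been observed in simulations \cite{BGW}. We know of no earlier limit theorem for the position of a shock in a Hamiltonian gas.

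Three observations drive the proof. First, Spohn's covariance formula involves the solution of the adjoint equation only \emph{inside the shock layer}. Second, the kernel of $L_F^*$ is $\UU$ at every $x$. Hence the derivative of the adjoint solution obeys a closed estimate, with no condition on the mass. Third, transverse frequencies of order $1/T$ are lower-order terms on the time scale $T$, so that no multidimensional stability theory is needed. For weak shocks, the estimate combines Kawashima's compensator, in the finite-rank form of \cite{MZ}, with Goodman's weights \cite{Go}; it is a dual form of the estimate of \cite{LY}. For strong shocks it follows by compactness from Assumption \ref{spec}.

Finally, we say what is not proved. For strong shocks, the existence of a regular profile and Assumption \ref{spec} are hypotheses. The limits are iterated, and a diagonal argument gives a joint limit only with an unspecified relation between $\mu$, $R$ and $T$. It would be of great interest to verify Assumption \ref{spec} at all Mach numbers, and to reach times at which the displacement exceeds the width of the layer.

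\section{The adjoint collision operator}\label{prelim}

We write $\la\cdot,\cdot\ra$ and $|\cdot|$ for the scalar product and norm of $\XX$. With $\la\xi\ra=(1+|\xi|^2)^{1/2}$, we set $|\psi|_j=|\la\xi\ra^{j/2}\psi|$. The corresponding $L^2$ norms in $x$ are $\|\cdot\|$ and $\|\cdot\|_j$. A subscript $M$ indicates the norm or scalar product of $L^2(M\,d\xi)$. Let $P$ be the orthogonal projector of $\XX$ onto $\UU$. For a function $\psi(x,\xi)$ we use the notation
\begin{equation}\label{split}
a=P\psi,\qquad w=\psi-a,\qquad\phi=\psi_x .
\end{equation}
Note that $L_f^*\psi=L_f^*w$ for every $f$.

\begin{lem}\label{Klem}
If $|f|\le\bM$, then $L_f^*=-\nu_f+K_f$, where $|\nu_f|\le C\la\xi\ra$ and $K_f$ is compact on $\XX$ with norm at most $C$. Moreover $\nu_F\ge C^{-1}\la\xi\ra$, uniformly in $x$.
\end{lem}

\begin{proof}
Take $\nu_f=\int Bf_*$. Then $K_f$ is a linear combination of positive operators dominated by $\psi\mapsto\int B\bM_*(\psi'+\psi_*'+\psi_*)$, which is compact on $\XX$ \cite{Gr}. On an $L^2$ space, a positive operator dominated by a compact one is compact \cite{DF}. The lower bound follows from $\int\xi_1F\,d\xi=\rho_-u_->0$ and $0\le F\le C\bM$.
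\end{proof}

By \eqref{reg}, $\cL_\eta$ is a bounded perturbation of a damped transport operator. It therefore generates a strongly continuous semigroup on $H^s(\RR;\XX)$ for $s=0,1,2$. We study it in the region
\begin{equation}\label{region}
|\eta|\le1/C_0,\qquad\re\lambda>C_0|\eta|,
\end{equation}
with $C_0$ large.

\begin{lem}\label{Tlem}
Assume \eqref{region}. Let $\cT=\lambda-\xi_1\D_x-i\eta\cdot\xi_\perp+\nu_F$, and let $\omega(x)>0$ satisfy $|\omega_x|\le\delta_0\omega$ with $\delta_0$ small. Then, for $\psi\in L^2(\omega\,dx;\XX)$,
\begin{align}
\int\omega|\psi|_{j+2}^2&\lesssim\int\omega|\cT\psi|_j^2,\label{T1}\\
\int\omega|\psi|_1^2&\lesssim\int\omega\big(|\mathbf 1_{|\xi|\le C}\psi|^2+|(\lambda-\cL_\eta)\psi|_{-1}^2\big).\label{T2}
\end{align}
Moreover, pointwise in $x$,
\begin{equation}\label{T3}
|\lambda|\,|\psi|_{-2}\lesssim|\phi|+|w|+|(\lambda-\cL_\eta)\psi| .
\end{equation}
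\end{lem}

\begin{proof}
For \eqref{T1}, multiply $\cT\psi$ by $\omega\bar\psi$ and integrate in $x$ at fixed $\xi$. Taking $j=-1$, using the boundedness of $K_F$ and absorbing large velocities gives \eqref{T2}. For \eqref{T3}, solve the equation for $\lambda\psi$. The one extra term is $|\eta||a|\lesssim C_0^{-1}|\lambda||\psi|_{-2}$, which is absorbed.
\end{proof}

If $\psi$ and $(\lambda-\cL_\eta)\psi$ lie in $H^s(\RR;\XX)$, induction in \eqref{T1} gives $\la\xi\ra\psi\in H^s(\RR;\XX)$. This justifies the integrations by parts below.

We recall two facts about a Maxwellian $M$, with norms and orthogonality taken in $L^2(M\,d\xi)$. The operator $L_M^*$ is symmetric, with kernel $\UU$, and $-\la L_M^*w,w\ra\ge C^{-1}|w|_1^2$ for $w\perp\UU$ \cite{Gr}. Also, there is a skew-symmetric operator $\cK$ of finite rank, whose range consists of polynomials, such that
\begin{equation}\label{kawa}
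\re\la\cK\xi_1\psi,\psi\ra\ge C^{-1}|a|^2-C|w|_1^2 .
\end{equation}
This is \cite[Proposition 4.2]{MZ}, written for $\psi=f/M$. The constants are locally uniform in $M$.

\section{The fluid-dynamical shock}\label{fluid}

Let $J_\pm(a)=\int\xi_1|a|^2M_\pm\,d\xi$ for $a\in\UU$. The functions
\[
e_\mp=\tfrac13|v|^2\mp c\,v_1,\qquad e_0=\tfrac13|v|^2-c^2,\qquad v_2,\qquad v_3
\]
form an orthogonal basis of $\UU$ in $L^2(M_+\,d\xi)$ which diagonalizes $J_+$. One has
\begin{equation}\label{Jdiag}
J_+(e_\mp)=2c^2p_+(u\mp c),\qquad J_+(e_0)=\tfrac23c^2p_+u,\qquad J_+(v_{2,3})=p_+u .
\end{equation}
So $J_+$ has exactly one negative direction. The same computation shows that $J_-$ is positive definite. With $q=u+\frac23d$, \eqref{RH} gives
\begin{equation}\label{jumps}
\int\big(1,\ v_1,\ \tfrac13|v|^2,\ v_2^2\big)(M_+-M_-)\,d\xi=\rho_-d\,\big(u^{-1},\ -1,\ q,\ u_-\big).
\end{equation}

\begin{lem}\label{mode}
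Let $\re\lambda>0$. The solutions $A:\RR_+\to\UU$ of
\begin{equation}\label{adjeuler}
\int e\,(\lambda-\xi_1\D_X-ik\cdot\xi_\perp)A\;M_+\,d\xi=0\quad\text{for all }e\in\UU
\end{equation}
with $\D_XA\in L^2$ are those for which $A(0)$ is a multiple of $\ell(\lambda,k)$. Moreover $J_+(\ell)<0$, and
\begin{equation}\label{lop}
\int(\lambda-ik\cdot\xi_\perp)\,\ell\,(M_+-M_-)\,d\xi=\Delta,\qquad|\Delta|\gtrsim|\lambda|^2+|k|^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $J_+$ is nondegenerate, \eqref{adjeuler} is a linear ODE with constant coefficients. Taking $e=\bar A$ gives $\D_XJ_+(A)=2\re\lambda\,|A|_{M_+}^2$. Hence the ODE has no imaginary eigenvalue, and the solutions with $\D_XA\in L^2$ are the decaying ones. The same identity shows that $J_+$ is negative definite on their initial values, which therefore form a space of dimension at most one.

Put $\beta=(u\lambda+cr)/(c^2-u^2)$, $\lambda_*=\lambda+u\beta$ and $n=(-\beta,ik)$. Then $\re\beta>0$, $\lambda_*^2=c^2\,n\cdot n$, and $\ell$ is a multiple of $\frac13\lambda_*|v|^2+c^2\,n\cdot v$. Gaussian integration shows that $(\lambda_*-n\cdot v)\ell$ is orthogonal to $\UU$. Thus $e^{-\beta X}\ell$ solves \eqref{adjeuler}.

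By \eqref{jumps}, the integral in \eqref{lop} equals
\[
\rho_-d\,\big(\lambda(c\lambda+ur)q+c\lambda(u\lambda+cr)+c\,u_-(r^2-\lambda^2)\big),
\]
which is $\Delta$ by \eqref{RH}. As a quadratic form in $(r,\lambda)$ with positive coefficients, $\Delta$ is a multiple of $(r+z_1\lambda)(r+z_2\lambda)$ with $\re z_j>0$. Now $\lambda$ and $r$ lie in the same closed quadrant, so $\re(r\bar\lambda)\ge0$. Hence $\Delta\ne0$ for $\re\lambda\ge0$ and $(\lambda,k)\ne0$, and homogeneity gives the bound.
\end{proof}

In particular $|\ell/\Delta|\lesssim(|\lambda|+|k|)^{-1}$. By the Paley--Wiener theorem, $b$ is well defined and $e^{-\gamma t}b(t,k)\in L^2(\RR_+)$ for all $\gamma>0$.

The next lemma is needed only for strong shocks. It is a linear analogue of the weighted contraction property of extremal shocks \cite{KV}.

\begin{lem}\label{diss}
If $a\in\UU$, $\int a\,(M_+-M_-)\,d\xi=0$ and $J_+(a)\le0$, then $a=0$.
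\end{lem}

\begin{proof}
Let $a_-,a_+,a_0$ be the coordinates of $a$ along $e_-,e_+,e_0$. By \eqref{jumps} and \eqref{Jdiag}, the hypotheses give
\[
(q+c)a_-=(c-q)a_++\tfrac23d\,a_0,\qquad
(c+u)|a_+|^2+\tfrac13u|a_0|^2\le(c-u)|a_-|^2 .
\]
If $a_-\neq0$, the Cauchy--Schwarz inequality yields
\[
(q+c)^2\le\frac{c-u}{c+u}(q-c)^2+(c-u)\frac{4d^2}{3u}<(q-c)^2+4cq,
\]
where we used $d<3u$ and $d<q$. This is absurd. So $a_-=0$, and $J_+$ is positive definite on the remaining directions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{brown}]
For $k=0$ one has $r=\lambda$ and $\ell=\lambda(c+u)e_-$. By \eqref{lop}, $b(t,0)$ is the constant $e_-/\int e_-(M_+-M_-)$. By Plancherel's theorem and dominated convergence, $b(\cdot,k)\to b(\cdot,0)$ in $L^2(e^{-2t}dt)$ as $k\to0$. Hence $\Gamma(t,s,k)\to D\min(t,s)$, which gives the Brownian limit. Explicitly,
\[
D=\frac{J_-(e_-)+2c^2p_+(c-u)}{\rho_-^2d^2(q+c)^2}.
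\]
As $\eps=\Ma-1\to0$, both terms of the numerator are $2c^3p_+\eps+O(\eps^2)$, and $d\sim\frac32c\eps$. As $\Ma\to\infty$, in units where $\rho_-=u=1$, we have $d,q\to3$, $c\to\sqrt5$, $p_+\to12$ and $J_-(e_-)\to36(\sqrt5-1)^2$. The two asymptotic formulas follow.

For $|k_0|=1$ one has $b(\cdot,k_0)\in L^2(\RR_+)$. So $\Gamma(t,t,k_0)$ is bounded, and tends to $\sigma^2$ by Plancherel's theorem. The integrand defining $\sigma^2$ is positive, since $J_-(\ell)>0\ge J_+(\ell)$. By homogeneity and rotation invariance, $\Gamma(t,t,k)=|k|^{-1}\Gamma(|k|t,|k|t,k_0)$. Dominated convergence in \eqref{hcov} gives (ii).
\end{proof}

\section{Kinetic formulation}\label{kinetic}

We now take the limits in $\mu$ and $R$.

\subsection{The Boltzmann--Grad limit}

\begin{theo}[\cite{DHM,OA}]\label{BG}
Let $0\le f_0\in C_c^\infty(\RR^6)$, and let $f$ be a classical solution of \eqref{boltz} on $[0,t_0]$ with datum $f_0$. Suppose that $0\le f\le Ce^{-\beta|\xi|^2}$ for some $\beta>0$. Consider real test functions in $C_c^\infty(\RR^6)$ and times in $[0,t_0]$, and let $\mu\to\infty$. Then $\pi_t(a)\to\int f(t)a$ in probability. Finite families of the variables $\zeta_t(a)$ converge in law to centered Gaussian vectors. The limiting covariance of $\zeta_t(a)$ and $\zeta_s(\tilde a)$, for $s\le t$, is
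\begin{equation}\label{cov}
\int f_0\,U(0,t)a\;U(0,s)\tilde a+\frac12\int_0^s\!\!\int B\,ff_*\,[U(\tau,t)a]\,[U(\tau,s)\tilde a]\,d\tau ,
\end{equation}
the inner integrals being over all position, velocity and angle variables. Here $U(\tau,t)a$ is the solution of $-\D_\tau\psi=\xi\cdot\nabla\psi+L^*_{f(\tau)}\psi$, $\psi(t)=a$, given by the Duhamel series about free transport.
\end{theo}

The first assertion follows from the convergence of the first two correlation functions in \cite[Theorem 1]{DHM}. The rest is the main theorem of \cite{OA} and the covariance formula in its Section 2. Both papers normalize $\int f_0=1$, to which one reduces by dilating space and time.

\subsection{A shock in a large cloud}

\begin{lem}\label{cloudlem}
Fix $t_0$. For large $R$, the solution $f^R$ of \eqref{boltz} with datum $f_0^R$ exists on $[0,t_0]$, is smooth and nonnegative, and satisfies
\[
|f^R-F^R|\le C(t_0)\,R^{-1}\bM^{1+\alpha/4}.
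\]
\end{lem}

\begin{proof}
The ansatz \eqref{cloud} exploits the invariance of the steady equation under $F\mapsto\chi F(\chi x,\xi)$ for constant $\chi$. Indeed,
\[
\xi\cdot\nabla F^R-Q(F^R,F^R)=(\xi\cdot\nabla\chi_R)\,(F+xF_x)(\chi_Rx,\xi)=O\big(R^{-1}\la\xi\ra\bM^{1+\alpha}\big).
\]
Put $\bM_1=\bM/\sup\bM$. If $|g|,|\tilde g|\le\bM_1^s$ with $1\le s\le1+\alpha$, then the bilinear collision operator satisfies $|Q(g,\tilde g)|\le C\la\xi\ra\bM_1^s$. Let $W=e^{\Lambda t}\bM_1^{s(t)}$, where $s$ decreases linearly from $1+\alpha/2$ to $1+\alpha/4$ on $[0,t_0]$. For any prescribed $C_1$ we have $\D_tW\ge C_1\la\xi\ra W$ if $\Lambda$ is large.

Integrating along free trajectories, we find that $N=\sup|f^R-F^R|/W$ satisfies
\[
N\le CR^{-1}+\tfrac14\big(N+e^{\Lambda t_0}N^2\big).
\]
The same estimate shows that the Duhamel map is a contraction on a ball of radius $O(1/R)$. This gives existence and the bound. Nonnegativity and smoothness propagate as usual for solutions with a Gaussian bound; the derivatives satisfy linear equations, which are estimated in the same way.
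\end{proof}

Since $F^R=F$ on any given compact set for large $R$, Theorem \ref{BG} and Lemma \ref{cloudlem} prove Theorem \ref{main}(i).

We pass to the limit $R\to\infty$ in \eqref{cov}, with test functions $a^{T,R}$. Let $Y_s$ be the space with norm $\sup_\xi\bM_1^s\|\psi(\cdot,\xi)\|_{L^2(\RR^3)}$. For $0\le s<\tilde s\le\frac14$, the operator $L_{f^R}^*$ maps $Y_s$ to $Y_{\tilde s}$ with norm $O((\tilde s-s)^{-1/2})$. Hence the $n$th term of the Duhamel series is $O((Ct_0\sqrt n)^n/n!)$ in $Y_{1/4}$, uniformly in $R$. Since $f^R\to F$ pointwise, each term converges in $L^2(\RR^3)$ at fixed $\xi$, by dominated convergence.

Therefore \eqref{cov} converges to the same expression with $f$ and $f_0$ replaced by $F$, and with
\[
a=S\,\vp(y/T),\qquad\tilde a=\tilde S\,\tilde\vp(y/T).
\]
We denote this limit, evaluated at the times $Tt$ and $Ts$, by $\mathcal C_T(t,s)$.

\subsection{The basic result}

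Centered Gaussian vectors converge when their covariances do. So Theorem \ref{main}(ii) is reduced to the following statement, in which $\beta_S=\iint S\,F_x\,dx\,d\xi$.

\begin{prop}\label{basic}
Under the hypotheses of Theorem \ref{main}\textup{(ii)}, for $0\le s\le t$,
\[
\lim_{T\to\infty}T^{-3}\,\mathcal C_T(t,s)=\beta_S\,\beta_{\tilde S}\int\Gamma(t,s,k)\,\hat\vp(k)\,\overline{\hat{\tilde\vp}(k)}\,dk .
\]
\end{prop}

\section{Proof of the basic result}\label{outline}

\subsection{The resolvent estimate}

We measure functions inside the shock layer by
\[
\|\psi\|_{\rm loc}^2=\int e^{-\vartheta|x|}\,|\psi|_{-2}^2\,dx .
\]

\begin{prop}\label{res}
Assume the hypotheses of Theorem \ref{main}\textup{(ii)}, and let $S\in C_c^\infty(\RR\times\RR^3)$. There are $s\in\{1,2\}$, $C_0$ and $C$ such that, in the region \eqref{region}, $\lambda$ belongs to the resolvent set of $\cL_\eta$ on $H^s(\RR;\XX)$, and $\psi=(\lambda-\cL_\eta)^{-1}S$ satisfies
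\begin{equation}\label{resest}
|\lambda|^2\|\psi\|_{\rm loc}^2+\int e^{-\vartheta|x|}\big(|\phi|^2+|w|^2\big)\,dx+\re\lambda\int_0^\infty|\phi|_{M_+}^2\,dx\le C .
\end{equation}
\end{prop}

This is proved in Section \ref{small} for weak shocks and in Section \ref{large} under Assumption \ref{spec}. We first show that it implies Proposition \ref{basic}.

\subsection{The low-frequency limit}

\begin{lem}\label{lowfreq}
For $\re\lambda>C_0|k|$, as $T\to\infty$,
\[
\psi_T:=T^{-1}(\lambda/T-\cL_{k/T})^{-1}S\longrightarrow\beta_S\,\ell/\Delta\quad\text{in }L^2(e^{-\vartheta|x|}dx;\XX).
\]
\end{lem}

\begin{proof}
By \eqref{resest}, $\psi_T$ is bounded in this space, while $\D_x\psi_T$ and $(1-P)\psi_T$ are $O(1/T)$. By the Poincar\'e inequality for the exponential weight, any sequence has a subsequence converging to a constant $a_\infty\in\UU$. We identify $a_\infty$.

Differentiating the profile equation gives $\iint F_x\,\cL_0\psi_T=0$. So integration of the equation for $\psi_T$ against $TF_x$ gives, in the limit,
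\begin{equation}\label{solv}
\int(\lambda-ik\cdot\xi_\perp)\,a_\infty\,(M_+-M_-)\,d\xi=\beta_S .
\end{equation}

Next let $A_T(X)=\psi_T(TX)$ for $X\ge0$. The last term of \eqref{resest} bounds $\D_XA_T$ in $L^2(\RR_+;L^2(M_+\,d\xi))$, and $A_T(0)\to a_\infty$. Thus a subsequence converges weakly in $H^1_{\rm loc}$ to a function $A$ with $\D_XA\in L^2$ and $A(0)=a_\infty$. The rescaled equation is
\[
(\lambda-\xi_1\D_X-ik\cdot\xi_\perp)A_T=T\,L^*_{M_+}A_T+T\,L^*_{F(TX)-M_+}A_T+S(TX).
\]
By \eqref{reg}, the last two terms tend to zero on $X\ge X_0$ for every $X_0>0$. Dividing by $T$, we get $L^*_{M_+}A=0$, so $A$ takes values in $\UU$. Integrating against $eM_+$ with $e\in\UU$, we get \eqref{adjeuler}. By Lemma \ref{mode}, $a_\infty$ is a multiple of $\ell$, and \eqref{solv} and \eqref{lop} determine the multiple.
\end{proof}

\begin{cor}\label{time}
Let $\psi_\eta(t)=e^{t\cL_\eta}S$ and $t_0>0$. Then
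\[
\int_0^{t_0}\big\|\psi_{k/T}(Tt)-\beta_S\,b(t,k)\big\|_{\rm loc}^2\,dt\longrightarrow0,
\]
and the integral is bounded uniformly for $k$ in a compact set and $T$ large.
\end{cor}

\begin{proof}
For large $\re\lambda$, the Laplace transform of $t\mapsto\psi_{k/T}(Tt)$ is $\psi_T$. By Proposition \ref{res}, $\psi_T$ is holomorphic in $\re\lambda>C_0|k|$ and satisfies $\|\psi_T\|_{\rm loc}\le C/|\lambda|$ there. By the Paley--Wiener theorem, Plancherel's formula holds on any line $\re\lambda=\gamma>C_0|k|$. Lemma \ref{lowfreq} and dominated convergence on that line give the result.
\end{proof}

\subsection{The covariance}

Define
\[
\cR(\psi,\tilde\psi)=\int B\,(F'F'_*-FF_*)\,\psi\,\overline{\tilde\psi_*}\;dx\,d\xi\,d\xi_*\,d\Omega .
\]
By \eqref{reg}, $|F'F'_*-FF_*|\lesssim e^{-\vartheta|x|}(\bM\bM_*)^{1+\alpha}$. So $\cR$ is bounded for the norm $\|\cdot\|_{\rm loc}$.

For real $\psi$ and at each $x$, one has the identity underlying Spohn's formula \cite{S}:
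\begin{equation}\label{spohn}
2\int F\psi\,L_F^*\psi-\int Q(F,F)\psi^2+\frac12\int BFF_*[\psi]^2=\int B(F'F'_*-FF_*)\psi\psi_* .
\end{equation}
Indeed, after symmetrization the left side equals
\[
\frac12\int BFF_*\big(2(\psi+\psi_*)[\psi]-[\psi^2]+[\psi]^2\big)=\int BFF_*(\psi'\psi'_*-\psi\psi_*).
\]
Taking $\psi\in\UU$ in \eqref{spohn}, and using $Q(F,F)=\xi_1F_x$, we find
\begin{equation}\label{RQ}
\cR(a,\tilde a)=\cQ(a,\tilde a)\qquad\text{for constant }a,\tilde a\in\UU .
\end{equation}

\begin{proof}[Proof of Proposition \ref{basic}]
If $\D_t\psi=\xi\cdot\nabla\psi+L_F^*\psi$, the first two terms of \eqref{spohn}, integrated in space, give $\frac d{dt}\int F\psi^2$. The bounds in $Y_{1/4}$ justify this computation. Insert the polarized identity in \eqref{cov} and take the Fourier transform in $y$. With $\eta=k/T$ and $\tilde\psi_\eta(t)=e^{t\cL_\eta}\tilde S$, we obtain
\begin{align*}
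T^{-3}\mathcal C_T(t,s)=\int\Big\{&\frac1T\,g\big(T(t-s)\big)\\
&+\int_0^s\cR\big(\psi_\eta(T(t-\tau)),\tilde\psi_\eta(T(s-\tau))\big)\,d\tau\Big\}\,\hat\vp\,\overline{\hat{\tilde\vp}}\,dk,
\end{align*}
where $g(t)=\iint F\tilde S\,\psi_\eta(t)\,dx\,d\xi$.

Moving $\cL_\eta$ onto $F\tilde S$, we see that $|g|+|\D_tg|\lesssim\|\psi_\eta\|_{\rm loc}$. By Corollary \ref{time}, $g$ is $O(\sqrt T)$ in $H^1(0,Tt_0)$, hence also uniformly. So the first term tends to zero. By Corollary \ref{time} and \eqref{RQ}, the second converges boundedly to $\beta_S\beta_{\tilde S}\Gamma(t,s,k)$.
\end{proof}

\section{Estimates for small amplitudes}\label{small}

\subsection{The profile}\label{smallprof}

By scaling, take $\rho_-=p_-=1$, and put $\eps=\Ma-1$. Let $M_0$ be the common limit of $M_\pm$ as $\eps\to0$. Let $\bM$ be the Maxwellian with the density and velocity of $M_0$ and $1+\kappa$ times its temperature, where $\kappa>0$ is small.

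Let $M=M(x,\xi)$ be the local Maxwellian of the Navier--Stokes profile. By \cite[Theorem 1.1]{MZ} and the bounds on that profile recalled there, for $\eps\le\eps_0(\kappa)$ there is a continuous profile $F$ such that, for $\pm x\ge0$ and $j\le2$,
\begin{equation}\label{MZ}
|\D_x^j(M-M_\pm)|+\eps^{-1}|\D_x^j(F-M)|\le C_\kappa\,\eps^{j+1}e^{-\vartheta|x|}\,\bM^{1+\alpha}.
\end{equation}
Here $\vartheta=\theta\eps$, and $\alpha,\theta\in(0,1]$ depend on $\kappa$. The profile is nonnegative \cite{LY}, hence regular. It is the nearly Maxwellian decay in \eqref{MZ} that allows $\bM$ both to dominate $F$ and to be close to it.

Set $m(x)=\eps^2e^{-\vartheta|x|}$. We shall also use a large parameter $H$, and choose $\kappa$, $H$, $\eps$ in this order. Constants $C$ are absolute, and $\delta$ denotes any quantity bounded by $C_\kappa(H^{-1}+H\eps)$. Lemma \ref{Klem} and the bilinear bound \cite[Corollary 2.4]{MZ} give, for $j=1,2$,
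\begin{equation}\label{close}
|(L_F^*-L_\bM^*)w|_{-1}\le(C\kappa+\delta)|w|_1,\qquad|L^*_{\D_x^jF}w|_{-1}\le C_\kappa m|w|_1 .
\end{equation}

We first treat the transverse term as a source. With $\re\lambda>0$ and the notation \eqref{split}, consider
\begin{equation}\label{eq0}
\lambda\psi-\xi_1\psi_x-L_F^*w=G
\end{equation}
and its derivative
\begin{equation}\label{eq1}
\lambda\phi-\xi_1\phi_x-L_F^*w_x=G_x+L^*_{F_x}w .
\end{equation}
Define
\begin{align*}
\cD&=\|\phi_x\|_1^2+\|w_x\|_1^2,\qquad\qquad\cZ=\int m\big(|a_x|^2+|w|_1^2\big),\\
\cG&=\int\big(|G_x|_{-1}+|G_{xx}|_{-1}\big)\big(|\phi|_1+|\phi_x|_1+m|w|_1\big)+\int m|G|_{-1}\big(|\phi|_1+|w|_1\big).
\end{align*}
We denote by $\cE$ any quantity bounded by $C\kappa\cD+\delta(\cD+\cZ)+C_\eps\cG$. Terms with an extra factor $m$ will be included in $\cE$ by means of $m\le\eps\sqrt m$.

\subsection{Microscopic and high-frequency estimates}

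\begin{lem}\label{microlem}
Solutions of \eqref{eq0} satisfy
\begin{gather}
\re\lambda\int m|w|^2+\int m|w|_1^2\le C\int m|a_x|^2+C\cG,\label{m1}\\
\re\lambda\,\|w_x\|^2+C^{-1}\|w_x\|_1^2\le\re\int\la\xi_1a_{xx},w_x\ra+\cE,\label{m2}\\
\re\lambda\,\|\phi_x\|^2+\|\phi_x\|_1^2\le C\big(\re\lambda\,\|\phi\|^2+\|w_x\|_1^2\big)+\cE.\label{m3}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{close}, $-L_F^*$ is coercive on $\UU^\perp$. Testing \eqref{eq0} with $mw$ and using $|m_x|\le\eps m$ gives \eqref{m1}. Testing \eqref{eq1} with $w_x$ gives \eqref{m2}. Testing the derivative of \eqref{eq1} with $\phi_x$ gives, by \eqref{close},
\[
\re\lambda\,\|\phi_x\|^2+C^{-1}\|w_{xx}\|_1^2\le\cE .
\]
Finally, test \eqref{eq1} with $\cK\phi_x$, where $\cK$ is associated with $\bM$. Since $\int\la\phi,\cK\phi_x\ra$ is real, \eqref{kawa} gives
\[
\|a_{xx}\|^2\le C\big(\|w_{xx}\|_1^2+\|w_x\|_1^2+\re\lambda\,\|\phi\|\,\|\phi_x\|\big)+\cE .
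\]
Adding a small multiple of this inequality to the preceding one gives \eqref{m3}.
\end{proof}

\subsection{The fluid estimate}

Let $\Pi(x)$ be the orthogonal projector of $L^2(M(x)\,d\xi)$ onto $\UU$. It is the identity on $\UU$, and $\Pi L_M^*=0$. By \eqref{MZ}, as operators into $\UU$,
\begin{equation}\label{Pi}
|\Pi-P|+|(\Pi-P)\xi_1|\le C\kappa+\delta,\qquad|\Pi_x|+|\Pi_{xx}|+|\Pi L_F^*|\le C_\kappa m .
\end{equation}
The operator $\mathcal A=\Pi\xi_1|_\UU$ is symmetric in $L^2(M(x)\,d\xi)$. As in Section \ref{fluid}, it has an orthonormal eigenbasis $r_1,\dots,r_5$, with $|\D_xr_j|\le C_\kappa m$. Its eigenvalues $\alpha_j$ are the characteristic speeds of the Navier--Stokes profile.

For $j\ge2$, $\alpha_j\ge C^{-1}$. The first eigenvalue, the velocity minus the sound speed, is $O(\eps)$. It is decreasing in $x$, because the velocity decreases and the temperature increases along the profile \cite{Gi}. Moreover $|\D_x\alpha_j|\le C_\kappa m$ and $\int|\D_x\alpha_1|\ge\eps/C$.

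Put $z=(\Pi\psi)_x=\sum z_jr_j$ and $z_\sharp=(z_2,\dots,z_5)$, so that
\begin{equation}\label{z}
z=a_x+\Pi w_x+\Pi_xw,
\end{equation}
and let
\[
\cY=\int|\D_x\alpha_1|\,|z_1|^2+m|z_\sharp|^2 .
\]

\begin{lem}\label{macrolem}
Solutions of \eqref{eq0} satisfy
\begin{gather}
C^{-1}\big(\re\lambda\,\|z\|^2+\cY\big)\le-\re\int\la\xi_1w_x,a_{xx}\ra+\cE,\label{f1}\\
\cZ\le C_\kappa(\cY+\cD+\cG).\label{f2}
\end{gather}
\end{lem}

\begin{proof}
Apply $\Pi$ to \eqref{eq0}, eliminate $a_x$ by \eqref{z}, and differentiate. This gives
\begin{equation}\label{zeq}
\lambda z-(\mathcal Az)_x=\varrho_x+(\Pi G)_x,
\end{equation}
where $\varrho=\Pi\xi_1w_x-\mathcal A\Pi w_x-\mathcal A\Pi_xw+\Pi L_F^*w$. Since $Pw=0$, \eqref{Pi} and \eqref{z} imply
\begin{equation}\label{rho}
\begin{aligned}
|\varrho-P\xi_1w_x|&\le(C\kappa+\delta)|w_x|+C_\kappa m|w|,\\
|z_x-a_{xx}|&\le(C\kappa+\delta)|w_{xx}|+C_\kappa m(|w_x|+|w|).
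\end{aligned}
\end{equation}

Following Goodman, set $\omega_1=1$, and $\omega_j=1+H\int_{-\infty}^xm$ for $j\ge2$. Define $\Sigma(x)$ on $\UU$ by $\la\tilde z,\Sigma z\ra=\sum\omega_j\tilde z_j\bar z_j$. Then $|\Sigma-1|\le C\kappa+\delta$ and $|\Sigma_x|\le C_\kappa Hm$. Test \eqref{zeq} with $\Sigma z$. The real part of the transport term is the integral of
\[
\frac12\sum_j\big(\alpha_j\D_x\omega_j-\omega_j\D_x\alpha_j\big)|z_j|^2+O\big(C_\kappa m|z|(|z_\sharp|+\eps|z_1|)\big).
\]
The error comes from $\sum\alpha_jz_j\D_xr_j$, and the factor $\eps$ from $\alpha_1=O(\eps)$. For $H$ large, this expression is at least
\[
\tfrac12|\D_x\alpha_1||z_1|^2+m|z_\sharp|^2-\delta m|z_1|^2 .
\]
On the right side, \eqref{rho} gives
\[
-\re\int\la\varrho,(\Sigma z)_x\ra=-\re\int\la\xi_1w_x,a_{xx}\ra+\cE,
\]
and the term containing $G$ is bounded by $C_\eps\cG$. This proves \eqref{f1}.

Next, integrate the inequality
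\[
|z_1(x)|^2\le2|z_1(\tilde x)|^2+2|x-\tilde x|\,\|\D_xz_1\|_{L^2}^2
\]
against $m(x)\,|\D_x\alpha_1(\tilde x)|\,dx\,d\tilde x$. Both $\int m$ and $\iint m(x)m(\tilde x)|x-\tilde x|$ are at most $C_\kappa\eps$. After division by $\eps$, we obtain
\[
\int m|z|^2\le C_\kappa\big(\cY+\|\D_xz_1\|^2_{L^2}\big)\le C_\kappa(\cY+\cD)+\delta\cZ .
\]
Together with \eqref{z} and \eqref{m1}, this gives \eqref{f2}.
\end{proof}

\subsection{Proof of Proposition \ref{res} for weak shocks}

When \eqref{m2} and \eqref{f1} are added, the two integrals cancel. By \eqref{z} and \eqref{m1},
\[
\re\lambda\,\|\phi\|^2\le C\re\lambda\,\big(\|z\|^2+\|w_x\|^2\big)+\cE .
\]
Using \eqref{m3}, we get $\re\lambda\,\|\phi\|_{H^1}^2+\cD+\cY\le\cE$. Now fix $\kappa$ small, then $H$ large, then $\eps$ small. By \eqref{f2}, the terms $\cD$ and $\cZ$ in $\cE$ are absorbed, and
\begin{equation}\label{Nest}
N^2:=\re\lambda\,\|\phi\|_{H^1}^2+\cD+\cZ\lesssim\cG .
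\end{equation}
From here on, constants may depend on $\eps$.

Let $(\lambda-\cL_\eta)\psi=g$ with $\psi,g\in H^2(\RR;\XX)$, in the region \eqref{region}. Then \eqref{eq0} holds with $G=g+i\eta\cdot\xi_\perp\psi$. We have $\|\phi\|_1^2\lesssim(1+1/\re\lambda)N^2$, and \eqref{T3} gives
\[
|\eta|^2\int m|\psi|_1^2\lesssim C_0^{-2}\big(N^2+\|g\|^2\big).
\]
So the transverse term contributes $O(C_0^{-1})(N^2+\|g\|^2)$ to $\cG$, and is absorbed for $C_0$ large.

If $g=S$, which has compact support, the remaining part of $\cG$ is $O(N)$. Thus $N\lesssim1$, and with \eqref{T3} this is \eqref{resest}.

For general $g$ we get $N\le C(\lambda)\|g\|_{H^2}$. Testing \eqref{eq0} with $w$ gives $\|w\|_1\lesssim\|\phi\|+|\eta|\|a\|+\|g\|$. With \eqref{T3}, it follows that $\|\psi\|_{H^2}\le C(\lambda)\|g\|_{H^2}$. Hence the half-plane $\re\lambda>C_0|\eta|$ contains no approximate eigenvalue of $\cL_\eta$, and therefore no boundary point of its spectrum. Since it is connected and meets the resolvent set, it lies in the resolvent set. \qed

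\section{Other amplitudes}\label{large}

We now prove Proposition \ref{res}, with $s=1$, for a regular profile satisfying Assumption \ref{spec}. Let $\delta_0\le\vartheta$ be as in Lemma \ref{Tlem}, and put $\omega_0=(1+\delta_0^2x^2)^{-1}$.

\subsection{Estimates at the end states}

\begin{lem}\label{ext}
Let $M$ be one of $M_\pm$, and take all norms in $L^2(M\,d\xi)$. In the region \eqref{region}, if $\psi\in L^2$ solves
\[
(\lambda-\xi_1\D_x-i\eta\cdot\xi_\perp-L_M^*)\psi=g_1+g_2,
\]
then
\[
\re\lambda\,\|\psi\|^2+\int\omega_0|\psi|^2\lesssim\int\omega_0^{-1}|g_1|^2+\frac{\|g_2\|^2}{\re\lambda}.
\]
\end{lem}

\begin{proof}
In this proof $P$, $w$ and $\cK$ refer to $M$. Let $E=(1-\D_x^2)^{-1}$. Both $E$ and $\D_xE$ are bounded on $L^2(\omega_0\,dx)$. Put
\[
I=\Big(\int\omega_0^{-1}|g_1|^2\Big)^{1/2}\Big(\int\omega_0|\psi|^2\Big)^{1/2}+\|g_2\|\,\|\psi\| .
\]
Test the equation with $\psi$ plus a small multiple of $\cK\D_xE\psi$. By \eqref{kawa} and $|\eta|\le\re\lambda$,
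\[
\re\lambda\,\|\psi\|^2+\|w\|_1^2+\|\D_xE^{1/2}\psi\|^2\lesssim I .
\]

The matrix $\mathcal A=P\xi_1|_\UU$ is symmetric and invertible, and $z=EP\psi$ solves
\[
\lambda z-\mathcal Az_x=\D_xEP\xi_1w+EP(i\eta\cdot\xi_\perp\psi+g_1+g_2).
\]
Testing with $(\int_{-\infty}^x\omega_0)\,\mathcal Az$ gives
\[
\int\omega_0|z|^2\lesssim\re\lambda\,\|\psi\|^2+\|w\|\big(\|z_x\|+\|\omega_0z\|\big)+I,
\]
hence $\int\omega_0|z|^2\lesssim I$. Finally, $\psi-z=w-\D_x^2EP\psi$ satisfies $\|\psi-z\|^2\lesssim I$. Young's inequality concludes the proof.
\end{proof}

Suppose now that
\begin{equation}\label{gen}
(\lambda-\cL_\eta)\psi=\tau S+g,\qquad\psi,g\in H^1(\RR;\XX),\quad\tau\in\mathbb C,
\end{equation}
and set
\[
N^2=\int e^{-\vartheta|x|}\big(|\phi|^2+|w|_1^2\big),\qquad
N_*^2=|\tau|^2+\Big(1+\frac1{\re\lambda}\Big)\|g\|_{H^1}^2 .
\]
The derivative satisfies
\begin{equation}\label{phieq}
(\lambda-\cL_\eta)\phi=L_{F_x}^*w+\tau S_x+g_x .
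\end{equation}
Let $\chi_\pm$ be smooth monotone cutoffs, equal to $1$ for $\pm x\ge0$ and to $0$ for $\pm x\le-1$. Apply Lemma \ref{ext} to $\chi_\pm\phi$, with $g_2=\chi_\pm g_x$. All other source terms are exponentially localized, by \eqref{reg} and $|\cdot|_{M_\pm}\lesssim|\cdot|_{-2}$. Returning to the norm of $\XX$ by \eqref{T2}, we obtain
\begin{equation}\label{far}
\int\omega_0|\phi|^2+\re\lambda\sum_\pm\int_{\pm x>0}|\phi|^2_{M_\pm}\lesssim N^2+N_*^2 .
\end{equation}
Testing \eqref{gen} with $\chi_\pm\psi$ in $L^2(M_\pm\,d\xi)$, we also obtain
\begin{equation}\label{flux}
\re\lambda\int\chi_\pm|\psi|_{M_\pm}^2+\int(\D_x\chi_\pm)\la\xi_1\psi,\psi\ra_{M_\pm}\le C(N+N_*)\|\psi\|_{\rm loc}+CN_*^2 .
\end{equation}

\subsection{Compactness in the shock layer}

\begin{lem}\label{comp}
If $C_0$ is large enough, solutions of \eqref{gen} in the region \eqref{region} satisfy $N\lesssim N_*$.
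\end{lem}

\begin{proof}
Otherwise there is a sequence of solutions $\psi_n$ with $N=1$, $N_*\to0$, $\eta_n\to0$ and $\eta_n/\re\lambda_n\to0$. We may assume that $\lambda_n$ has a limit $\lambda$, possibly infinite. Put $\bar a_n=\int_0^1P\psi_n\,dx$ if $\lambda=0$, and $\bar a_n=0$ otherwise. By \eqref{T3}, $\lambda_n\psi_n$ is bounded in $\|\cdot\|_{\rm loc}$. By \eqref{far}, the functions $V_n=\psi_n-\bar a_n$ satisfy $|V_n(x)|\lesssim(1+|x|)^{3/2}$.

\medskip
{\bf a)} \emph{One has $\lambda_n\bar a_n\to0$.} We need only consider $\lambda=0$. Let $a_\infty\in\UU$ be a limit point of $\lambda_n\bar a_n$. Along the corresponding subsequence, $\lambda_n\psi_n\to a_\infty$ in $L^2(e^{-\vartheta|x|}dx;\XX)$. Integrating \eqref{gen} against $F_x$ gives $\int a_\infty(M_+-M_-)\,d\xi=0$. Multiplying \eqref{flux}, with the plus sign, by $|\lambda_n|^2$ gives $J_+(a_\infty)\le0$. By Lemma \ref{diss}, $a_\infty=0$.

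\medskip
{\bf b)} \emph{The functions $V_n$ tend weakly to zero.} If $\lambda=\infty$, this follows from the bound on $\lambda_n\psi_n$. If $\lambda$ is finite, step a) shows that any weak limit $V$ solves $\cL_0V=\lambda V$. By Assumption \ref{spec}, $V$ is a constant element of $\UU$, so $\lambda V=0$. If $\lambda=0$, then $\int_0^1PV=0$ by construction. In either case $V=0$. It follows that $\phi_n=\D_xV_n$ also tends weakly to zero.

\medskip
{\bf c)} \emph{The functions $K_FV_n$ and $K_F\phi_n$ tend to zero in $L^2(e^{-\delta_0|x|}dx;\XX)$.} This is velocity averaging \cite{GLPS}. Let $W_n$ be $V_n$ or $\phi_n$ multiplied by a cutoff in $x$. Then
\[
G_n=(\lambda_n-\xi_1\D_x-i\eta_n\cdot\xi_\perp)W_n
\]
is bounded in $\|\cdot\|_{-2}$. For $p\in C_c(\RR^3)$ and $\Lambda>0$, the Fourier transforms in $x$, at frequency $k_1$, satisfy
\[
|\la\hat W_n,p\ra|\lesssim\big|\{\xi\in\operatorname{supp}p:|\lambda_n-ik_1\xi_1-i\eta_n\cdot\xi_\perp|\le\Lambda\}\big|^{1/2}|\hat W_n|+\Lambda^{-1}|\hat G_n|_{-2}.
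\]
The measure on the right is $O(\Lambda/|k_1|)$, uniformly in $n$. So $\la W_n,p\ra$ is relatively compact in $L^2$, and tends to zero by b). Now $K_{F(x)}$ is compact and norm-continuous in $x$, by Lemma \ref{Klem}. This proves the claim on bounded intervals, and the polynomial bounds control the rest.

\medskip
{\bf d)} Apply \eqref{T1} with the weight $e^{-\delta_0|x|}$. By a) and c), $\cT V_n\to0$, and so $\int e^{-\delta_0|x|}|V_n|_2^2\to0$. Then \eqref{phieq} and c) give $\cT\phi_n\to0$, and so $\int e^{-\delta_0|x|}|\phi_n|^2\to0$. This contradicts $N=1$.
\end{proof}

\subsection{Proof of Proposition \ref{res} under Assumption \ref{spec}}

With $\tau=1$ and $g=0$, Lemma \ref{comp}, \eqref{far} and \eqref{T3} give \eqref{resest}.

With $\tau=0$ and $\lambda$ fixed, the same estimates and \eqref{flux} bound $\psi$ and $\phi$ in $L^2(\RR_\pm;L^2(M_\pm\,d\xi))$ by $C(\lambda)\|g\|_{H^1}$. By \eqref{T2} with $\omega=1$, it follows that $\|\psi\|_{H^1}\le C(\lambda)\|g\|_{H^1}$. As at the end of Section \ref{small}, the half-plane $\re\lambda>C_0|\eta|$ therefore lies in the resolvent set. This completes the proof of Proposition \ref{res}, and with it that of Theorem \ref{main}. \qed

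\end{document}
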